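\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dev}{\mathrm{dev}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title{\bf Zollfrei anti-self-dual conformal structures from positivity of intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
LeBrun and Mason showed that neutral anti--self--dual conformal structures close to the standard one on $S^2\times S^2$ are Zollfrei, that is, all their null geodesics are embedded circles. We remove the smallness assumption. Anti--self--duality survives uniform limits, and the Zollfrei condition is both open and closed in the uniform topology. Hence every anti--self--dual deformation of the standard structure, however large, comes from holomorphic discs in $\CP^3$. We also prove that every scalar--flat neutral K\"ahler metric on a rational or ruled surface is Zollfrei.

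These results rest on several global characterisations of the Zollfrei condition. For example, it holds if and only if the manifold fibres over $S^2$ with definite fibres, and the manifold is then diffeomorphic to $S^2\times S^2$ with one spacelike and one timelike ruling.
\end{abstract}

\section{Introduction}

In neutral signature $++--$ the anti--self--duality (ASD) condition on a conformal structure is an integrable system of ultrahyperbolic type. Much is known about its local solutions. In particular Dunajski and West \cite{DW} found all those with a null conformal Killing vector (see also \cite{Cal}), and asked about their global properties. Much less is known on compact manifolds, where the elliptic estimates of the Riemannian theory are missing. The classification results of \cite{Pet,Kam,DGM} assume a compatible complex structure or a symmetry.

The main global result without such assumptions is due to LeBrun and Mason \cite{LM}. A neutral metric is called \emph{Zollfrei} if all its null geodesics are embedded circles. The model is the difference $g_0$ of two unit round metrics on $S^2\times S^2$. LeBrun and Mason proved that a space--time orientable Zollfrei ASD manifold is homeomorphic to $S^2\times S^2$, and that it parametrises a family of holomorphic discs in $\CP^3$ with boundary on a totally real $\RP^3$. This description is now also used in scattering theory \cite{Mas}.

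To apply it one has to know that the null geodesics close up. It is shown in \cite{LM} that this condition is $C^2$--open among ASD metrics, so it holds near $g_0$. Nakata \cite{Nak} used Radon transforms to verify it for the circle--invariant K\"ahler metrics of Tod \cite{Tod} and Kamada \cite{Kam}. This leaves two questions. Can the Zollfrei property be lost under a large deformation? Can it fail for a scalar--flat K\"ahler metric on $\CP^1\times\CP^1$ without symmetry? We show that the answer to both is no.

All metrics are smooth and all manifolds connected. We assume that $M$ is oriented and \emph{space--time oriented}, meaning that a maximal positive subbundle of $TM$ is oriented. This can always be arranged if $M$ is simply connected. A surface is \emph{definite} if the induced metric is positive or negative definite. On an ASD manifold, each self--dual null plane ($\alpha$--plane) is tangent to a maximal immersed totally null surface, called an $\alpha$--surface. These surfaces are naturally oriented. We write $i(L,L')$ for the number of pairs in $L\times L'$ with the same image in $M$.

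In Section \ref{compact} we prove the following:

\begin{theorem}\label{main}
Let $(M,[g])$ be a compact neutral ASD conformal structure. The following are equivalent.
\begin{enumerate}
\item[(a)] $[g]$ is Zollfrei.
\item[(b)] Every null geodesic is closed, possibly with self--intersections.
\item[(c)] $i(L,L')$ is finite for any two distinct $\alpha$--surfaces $L,L'$.
\item[(d)] Some $\alpha$--surface is an immersed sphere, and some closed two--form on $M$ is positive on all $\alpha$--planes.
\item[(e)] There is a submersion $M\to S^2$ with definite fibres.
\item[(f)] There is a diffeomorphism $M\cong S^2\times S^2$ such that $g$ is positive definite on every sphere of one ruling and negative definite on every sphere of the other.
\end{enumerate}
\end{theorem}

Conditions (c) and (e) can be handled without any control of the derivatives of the metric. In Section \ref{limits} we use them to answer the first question.

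\begin{theorem}\label{closed}
Let $g_n$ be neutral ASD metrics on $M$ which converge locally uniformly to a smooth neutral metric $g$.
\begin{enumerate}
\item The metric $g$ is ASD.
\item Let $M$ be compact. Then $g$ is Zollfrei if and only if $g_n$ is Zollfrei for all large $n$.
\end{enumerate}
\end{theorem}

The Zollfrei metrics therefore form a union of connected components of the space of ASD metrics, for the $C^0$ topology and for every finer one. In particular every ASD metric in the component of $g_0$ arises from a totally real $\RP^3\subset\CP^3$.

The second question is answered in Section \ref{kahler}. A neutral K\"ahler surface with K\"ahler form $\omega$ is oriented by $\omega\wedge\omega$, which is opposite to the complex orientation. We write $c_1(\omega)$ for the first Chern class of the symplectic manifold $(M,\omega)$.

\begin{theorem}\label{sfk}
Let $(M,g,J)$ be a compact scalar--flat neutral K\"ahler surface. The following are equivalent.
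\begin{enumerate}
\item $g$ is Zollfrei.
\item $c_1(\omega)\cdot[\omega]>0$.
\item $(M,J)$ is rational or ruled.
\end{enumerate}
In this case $(M,J)=\CP^1\times\CP^1$, and $g$ arises from holomorphic discs with boundary on a totally real $\RP^3\subset\CP^3$.
\end{theorem}

The last sentence is Theorem D of \cite{LM}, where the Zollfrei property is a hypothesis. Our contribution is that this hypothesis holds automatically. We do not assume that $g$ can be deformed to $g_0$.

The proofs use the fact that all $\alpha$--surfaces are holomorphic curves for one almost complex structure, and so intersect each other positively. The area of one of them is then bounded by its intersections with finitely many others. This bound takes the place of elliptic estimates. The importance of volume bounds for compact leaves goes back to Edwards, Millett and Sullivan \cite{EMS}, and Sullivan's example \cite{Sul} shows that they can fail for general foliations.

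Section \ref{alpha} contains the local geometry. Examples are given in Section \ref{examples}, and Section \ref{outlook} says what remains open. The theorems which we quote from foliation theory and symplectic topology are stated in the Appendix as (A1)--(A7).

\section{$\alpha$--surfaces}\label{alpha}

\subsection{$\alpha$--planes as complex lines}

Choose a $g$--orthogonal splitting $TM=T_+\oplus T_-$ into oriented positive and negative plane bundles, compatible with the orientation of $M$. Let $h$ be the Riemannian metric obtained by reversing the sign of $g$ on $T_-$. Lengths and areas are measured with $h$. Let $I$ be the almost complex structure which rotates both $T_+$ and $T_-$ by $+\pi/2$.

The $\alpha$--planes are the graphs of the complex linear $h$--isometries $T_+\to T_-$. We orient them as complex lines. The metric $g$ is $I$--invariant, so on a complex line it is either definite or zero. This gives three facts.
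\begin{itemize}
\item A complex line is either definite or an $\alpha$--plane.
\item Distinct $\alpha$--planes at a point are transverse and intersect positively.
\item A definite plane is transverse to every $\alpha$--plane, as it contains no non--zero null vector.
\end{itemize}

The $\alpha$--planes form a circle bundle $p:F\to M$, the real projective primed spin bundle. Let $e_\pm$ be the Euler classes of $T_\pm$, and put
\[
c=e_++e_-=c_1(TM,I),\qquad e=e_--e_+ .
\]
Then $e$ is the Euler class of $F$, and both $c$ and $e$ reduce to $w_2$ modulo 2. If $M$ is compact, with Euler characteristic $\chi$ and signature $\tau$, then $e_+e_-=\chi$ and $e_+^2+e_-^2=p_1=3\tau$. Hence
\begin{equation}\label{squares}
c^2=3\tau+2\chi,\qquad e^2=3\tau-2\chi .
\end{equation}

\subsection{The twistor foliation}\label{foliation}

We recall some results from \cite{Pen} and \cite[Section 3]{LM}. The latter uses the opposite orientation, so our $\alpha$--surfaces are called $\beta$--surfaces there.

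For any neutral metric, a surface whose tangent planes are $\alpha$--planes is totally geodesic. Its tangent planes are roots of the binary quartic defined by the self--dual Weyl tensor $W_+$. If $W_+=0$ then every $\alpha$--plane is tangent to such a surface, and the lifts of these surfaces define a foliation $\cF$ of $F$. We identify $\alpha$--surfaces with the leaves of $\cF$. Each null geodesic is a geodesic of an $\alpha$--surface.

The normal bundle $TF/T\cF$ has rank three and is flat along the leaves. If a leaf $L$ has trivial holonomy, parallel transport identifies this bundle with $L\times\R^3$. The oriented direction of the fibre of $p$ then defines the \emph{developing map}
\begin{equation}\label{dev}
\dev:L\longrightarrow S^2 .
\end{equation}
It is a local diffeomorphism which sends geodesics into great circles.

An $\alpha$--plane $\Pi$ projects isomorphically to $T_+$ and to $T_-$, and $T_+$ maps isomorphically to $TM/\Pi$. All these maps are complex linear. Therefore
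\begin{equation}\label{pullback}
p^*e=0,\qquad p^*c=2\,e(T\cF),
\end{equation}
where $e(T\cF)$ is the Euler class of the tangent bundle of the foliation. For a compact $\alpha$--surface $L$ we obtain
\begin{equation}\label{leaf}
e\cdot L=0,\qquad c\cdot L=2\chi(L),\qquad L\cdot L=\chi(L)+2\delta,
\end{equation}
where $\delta$ is the number of unordered pairs of distinct points of $L$ with the same image in $M$. If $L$ and $L'$ are compact and distinct, positivity gives
\begin{equation}\label{positive}
i(L,L')=L\cdot L' .
\end{equation}

\subsection{Sheets}

A \emph{box} at $x\in M$ is a system of coordinates $(z,w)\in\C^2$, centred at $x$ and defined near $K=\{|z|\le2,\ |w|\le8\}$, with two properties on $K$. The planes $z=\mathrm{const}$ are negative definite, and every $\alpha$--plane is the graph $dw=\lambda(dz)$ of a real linear map with
\begin{equation}\label{slope}
\tfrac12|v|<|\lambda v|<2|v|\qquad(v\ne0).
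\end{equation}
Both conditions are open in the uniform topology on metrics.

To construct a box, take coordinates in which $g_x$ is a positive multiple of $|dz|^2-|dw|^2$ and the $\alpha$--planes at $x$ are $w=e^{i\theta}z$, and multiply them by a large constant. We always construct boxes for $g$ in this way. By \emph{shrinking} the box we mean increasing the constant. In the limit the rescaled metric converges smoothly to the flat one.

\begin{lemma}\label{sheets}
In a box for an ASD metric, every $\alpha$--plane at a point with $|z|,|w|\le1$ is tangent to a unique piece of $\alpha$--surface of the form $w=u(z)$, $|z|<2$. The function $u$ is $2$--Lipschitz and depends smoothly on the $\alpha$--plane. If $u(0)=0$ then
\begin{equation}\label{lower}
|u(z)|\ge|z|/2\qquad\text{for }|z|<1/2 .
\end{equation}
\end{lemma}

We call these graphs \emph{sheets}. By uniqueness, distinct sheets in a box have disjoint lifts to $F$.

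\medskip
\emph{Proof.} By (\ref{slope}), $z$ is a local coordinate on each leaf. Lift to the given leaf the straight segments in $|z|<2$ which start at the given point. They have length less than $3$, so $|w|<7$ along the lifts. The lifts thus stay in the compact set $p^{-1}(K)$ and exist over the whole of each segment. They sweep out the required graph. Uniqueness and smooth dependence follow from the same properties for ordinary differential equations.

Let $u(0)=0$. Lifting the radii of the disc $|w|<1$ in the same way gives a $2$--Lipschitz graph $z=v(w)$ through the same point of $F$. If $|z|<1/2$ then $|u(z)|<1$, and uniqueness of path lifting gives $z=v(u(z))$. This implies (\ref{lower}). $\square$

\section{Compact $\alpha$--surfaces}\label{compact}

In this section $(M,[g])$ is compact and ASD. The leaves of $\cF$ are then complete, and the areas of their unit balls have a common positive lower bound. A leaf of finite area is therefore compact, with diameter bounded in terms of its area. A leaf diffeomorphic to $S^2$ is called an \emph{$\alpha$--sphere}.

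\subsection{Area bounds}

\begin{lemma}\label{area}
There are non--empty open sets $O_1,\dots,O_m\subset F$ and a constant $C$ with the following property. If $L_j$ is a leaf meeting $O_j$ for each $j$, then every leaf $L$ different from all the $L_j$ satisfies
\[
\mathrm{Area}(L)\le C\sum_{j=1}^m i(L,L_j).
\]
\end{lemma}

\emph{Proof.} Take a box at $x$. Say that a sheet $u$ is \emph{near} $e^{i\theta}$ if
\[
|u(z)-e^{i\theta}z|<1/2\qquad\text{for }|z|\le1 .
\]
After shrinking the box, the sheet tangent to $w=e^{i\theta}z$ at the origin is near $e^{i\theta}$, for every $\theta$. By continuity $x$ has a neighbourhood $V$ such that every sheet meeting $V$ is near some $e^{i\theta}$. There are also non--empty open sets $O_\pm\subset F$ whose sheets are near $\pm1$. Let $u_\pm$ be two such sheets, contained in leaves $L_\pm$.

Suppose that $u$ is near $e^{i\theta}$. For one choice of sign we have $|e^{i\theta}\mp1|\ge\sqrt2$. On the unit circle $u-u_\pm$ differs from $(e^{i\theta}\mp1)z$ by less than $1$. It therefore has winding number one, and vanishes somewhere in the unit disc. So every sheet meeting $V$ meets $u_+$ or $u_-$.

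It follows that at most $i(L,L_+)+i(L,L_-)$ sheets of $L$ meet $V$. The area of a sheet is bounded by a constant depending only on the box. To finish, cover $M$ by finitely many sets $V$. $\square$

\begin{lemma}\label{spread}
Suppose that there is an $\alpha$--sphere, and that the $\alpha$--spheres in each class in $H_2(M)$ have bounded area. Then every leaf is a sphere. The hypotheses hold if the union of the $\alpha$--spheres is dense in $F$.
\end{lemma}

\emph{Proof.} Let $\Omega\subset F$ be the union of the $\alpha$--spheres in a homology class which contains one. It is open by (A1). As $F$ is connected, it is enough to show that $\Omega$ is closed.

Let $y_n\in\Omega$ converge to $y$, and let $S_n$ and $L$ be the leaves through $y_n$ and $y$. The $S_n$ have diameter at most some constant $D$. A uniform limit of leafwise paths of bounded speed is leafwise, as one sees in a foliation chart. By the Arzel\`a--Ascoli theorem, every accumulation point of the sets $S_n$ lies in $L$, within leafwise distance $D$ of $y$. Conversely, holonomy along paths from $y$ shows that every point of $L$ is such an accumulation point.

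Thus $L$ is compact, and for large $n$ the sphere $S_n$ lies in a tubular neighbourhood of $L$ whose fibres are transverse to $\cF$. The projection $S_n\to L$ is a covering. Since $L$ is orientable, it is a sphere. By (A1) it is homologous to $S_n$ for large $n$, so $y\in\Omega$.

If the $\alpha$--spheres are dense, choose the leaves $L_j$ of Lemma \ref{area} among them. By (\ref{positive}), any other $\alpha$--sphere $S$ has area at most $C\sum_j S\cdot L_j$. $\square$

\subsection{A symplectic form from a transverse volume}

A \emph{transverse volume form} is a closed, nowhere vanishing three--form on $F$ with kernel $T\cF$. The next lemma is a Crofton construction. Symplectic forms on smooth projective planes are obtained in a similar way in \cite{McK}.

\begin{lemma}\label{crofton}
Let $\nu$ be a transverse volume form. After a change of sign of $\nu$ if necessary, its fibre integral $\omega_\nu=p_*\nu$ is a symplectic form with $\omega_\nu(v,Iv)>0$ for all $v\ne0$. If $F$ is oriented by the leaves together with $\nu$, then
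\begin{equation}\label{fubini}
\int_F p^*\beta\wedge\nu=\int_M\beta\wedge\omega_\nu
\end{equation}
for every two--form $\beta$ on $M$.
\end{lemma}

\emph{Proof.} Let $\partial_\theta$ generate the fibres of $p$. At a point $\Pi\in F$ the form $\nu(\partial_\theta,\cdot,\cdot)$ descends to a non--zero area form on the complex line $TM/\Pi$. Choose the sign of $\nu$ so that these area forms are positive. Their values on $(v,Iv)$ are then positive unless $v\in\Pi$, and this happens for at most one $\Pi$ in each fibre. Integration over the fibre gives $\omega_\nu(v,Iv)>0$. Fibre integration commutes with $d$, so $\omega_\nu$ is symplectic. Formula (\ref{fubini}) is Fubini's theorem. $\square$

\medskip
In particular $\omega_\nu$ induces the given orientation of $M$, and $c_1(\omega_\nu)=c$.

\begin{proposition}\label{rulings}
Suppose that every leaf is a sphere. Then the $\alpha$--spheres are embedded in $M$, any two of them meet in exactly two points, and conditions (d) and (f) of Theorem \ref{main} hold.
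\end{proposition}

\emph{Proof.} By (A1) the leaves are the fibres of a sphere bundle $F\to\cT$ over a closed oriented three--manifold. Let $\nu$ be the pull--back of a volume form of total mass one, and let $S$ be the homology class of the $\alpha$--spheres. Lemma \ref{crofton} gives (d). By (\ref{fubini}), the class $[\omega_\nu]$ is Poincar\'e dual to $S$. Thus (\ref{leaf}) gives $c\cdot[\omega_\nu]=4$ and $S\cdot S\ge2$.

By (A4), $M$ is a blow--up of $\CP^2$ or of a sphere bundle over a surface. If that surface had positive genus, every spherical class would be a combination of the fibre and the exceptional classes, and would have non--positive square. Hence $M$ is simply connected and $b_+=1$. By (\ref{squares}) we have $e^2=-3-5b_-\ne0$.

The Gysin sequence of $F\to M$ now gives $b_1(F)=0$ and $b_2(F)=b_2(M)-1$. So $\cT$ is a rational homology sphere, and the fibration $F\to\cT$ gives $b_2(F)\le1$. Since $p^*c$ is non--zero on a leaf, $b_2(F)=1$. Therefore $M$ is $S^2\times S^2$ or $\CP^2\#\overline{\CP^2}$, and
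\[
c^2=8,\qquad e^2=-8,\qquad e\cdot S=0,\qquad c\cdot S=4 .
\]

On $\CP^2\#\overline{\CP^2}$, in a diagonal basis, the first two equations force $c=(\pm3,\pm1)$ and $e=(\pm1,\pm3)$. The third gives $S=k(3,\pm1)$ for an integer $k$. Then $c\cdot S$ is $\pm8k$ or $\pm10k$, which contradicts the fourth.

So $M=S^2\times S^2$, and $c$ and $e$ are even. In a suitable basis with $A^2=B^2=0$ and $A\cdot B=1$, the four equations give
\[
c=2(A+B),\qquad e=\pm2(A-B),\qquad S=A+B .
\]
Thus $S\cdot S=2$. By (\ref{leaf}) the $\alpha$--spheres are embedded, and by (\ref{positive}) any two meet twice.

The class $[\omega_\nu]$ is proportional to $c$. By (A6), $\omega_\nu$ is diffeomorphic to a product form, and the factors have equal area. Their classes are $A$ and $B$, as these are the only classes of square zero on which $c$ takes the value $2$. By (A7) the $I$--holomorphic spheres in these two classes are the rulings of a diffeomorphism $M\cong S^2\times S^2$.

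Let $R$ be one of these spheres. If $R$ were tangent to an $\alpha$--plane, it would meet the corresponding $\alpha$--sphere with multiplicity at least two. This is impossible because $R\cdot S=1$. So every tangent plane of $R$ is definite, and the sign is constant on each ruling. If $R$ is positive, its tangent and normal bundles are isomorphic to $T_+$ and $T_-$, so $e\cdot R=-2$. If it is negative, $e\cdot R=2$. Since $e\cdot A=-e\cdot B$, the rulings have opposite signs. This is (f). $\square$

\subsection{Characterisations of the Zollfrei condition}

\emph{Proof of Theorem \ref{main}.} Let (s) be the statement that every leaf is a sphere. By Proposition \ref{rulings}, (s) implies (c), (d) and (f). Clearly (f) implies (e), and (a) implies (b). Four implications remain.

\medskip
\textbf{(e) implies (a).} Let $f:M\to S^2$ be the submersion. Its fibres are transverse to all $\alpha$--planes. Hence $f\circ p$ is a local diffeomorphism on each leaf, and the inverse of its derivative is bounded because $F$ is compact. The leaves are complete, so each covers $S^2$ and is mapped diffeomorphically onto it. Every $\alpha$--surface is thus an embedded sphere in $M$. Its developing map (\ref{dev}) is a diffeomorphism, so its geodesics are embedded circles. These geodesics include all the null geodesics of $M$.

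\medskip
\textbf{(b) implies (s).} Let $L$ be a leaf with trivial holonomy, and let $y\in L$. A null direction lies in a unique $\alpha$--plane, so the geodesics of $L$ close up in $L$. The developing map sends each of them onto a great circle by a covering. Hence every great semicircle from $\dev(y)$ to its antipode lifts to a path in $L$ starting at $y$.

These lifts depend continuously on the semicircle. Their end points lie in a discrete fibre of $\dev$, and so coincide. We obtain a continuous section of $\dev$, whose image is open and closed in $L$. Thus $L$ is a sphere. By (A2) the $\alpha$--spheres are dense, and Lemma \ref{spread} applies.

\medskip
\textbf{(c) implies (s).} Given a leaf $L$, choose the leaves $L_j$ in Lemma \ref{area} different from $L$. Then $L$ has finite area, so it is compact. If it has trivial holonomy then (\ref{dev}) is a covering, and $L$ is a sphere. Again we conclude by (A2) and Lemma \ref{spread}.

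\medskip
\textbf{(d) implies (s).} Let $\beta$ be the closed two--form. As $F$ is compact, there is a constant $C$ with $\mathrm{Area}(S)\le C\int_S\beta$ for all $\alpha$--spheres $S$. The right hand side depends only on the homology class of $S$, so Lemma \ref{spread} applies. $\square$

\section{Uniform limits}\label{limits}

Let $g_n\to g$ be as in Theorem \ref{closed}. We do not yet know that $g$ is ASD, and the connections of the $g_n$ need not converge. However, a box for $g$ is a box for $g_n$ when $n$ is large. By Lemma \ref{sheets}, every sequence of $g_n$--sheets in it has a uniformly convergent subsequence.

\begin{lemma}\label{weak}
Let $u_n$ be sheets for $g_n$ which converge uniformly to $u$. Then $u$ is smooth, and the tangent planes of its graph are $\alpha$--planes for $g$.
\end{lemma}

\emph{Proof.} A two--plane is an $\alpha$--plane if and only if all anti--self--dual two--forms vanish on it. Let $\beta$ be anti--self--dual for $g$, and let $\beta_n$ be its anti--self--dual part for $g_n$. Then $\beta_n\to\beta$ uniformly on the box.

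Put $U_n(z)=(z,u_n(z))$ and $U(z)=(z,u(z))$. The $U_n$ are uniformly Lipschitz, so the $2\times2$ minors of $dU_n$ converge weak--$*$ in $L^\infty$ to those of $dU$. This is the weak continuity of Jacobians \cite{Res}, which follows from the identity $da\wedge db=d(a\,db)$. We can therefore pass to the limit in $U_n^*\beta_n=0$, and get $U^*\beta=0$ almost everywhere. So almost every tangent plane of the graph is an $\alpha$--plane.

For regularity, choose the splitting of $TM$ so that $T_-$ is tangent to the planes $z=\mathrm{const}$. Then $I$ induces complex structures $j_+$ and $j_-$ on the $z$--plane and the $w$--plane, which depend smoothly on $(z,w)$. The graph is $I$--complex, which is an equation of the form
\[
du\circ j_+(z,u)-j_-(z,u)\circ du=b(z,u)
\]
with $b$ smooth. Evaluated on a fixed vector $v\ne0$, this is a first order system for $u$ with symbol $\xi(j_+v)-\xi(v)j_-$. The symbol is invertible for $\xi\neq0$. Regarded as a linear elliptic system it has Lipschitz coefficients, so $u$ has H\"older continuous derivatives. Iterating the Schauder estimates shows that $u$ is smooth. $\square$

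\medskip
Uniform convergence gives no control of the tangent plane at a point. We use a winding number to show that there are nevertheless enough limits.

\begin{lemma}\label{rays}
Fix a box for $g$ and an open ray $r\subset\C$ from the origin. For all large $n$ there is a $g_n$--sheet $u_n$ with $u_n(0)=0$, $u_n(1/4)\in r$ and $|u_n(1/4)|\ge1/8$.
\end{lemma}

\emph{Proof.} Let $u_{n,\theta}$ be the circle of $g_n$--sheets through the origin. For real $0<t\le1/4$ the loops $\theta\mapsto u_{n,\theta}(t)/t$ avoid zero by (\ref{lower}). They extend continuously to $t=0$, where the loop is given by the slopes of the $\alpha$--planes of $g_n$ at the origin. For large $n$ this loop is uniformly close to $\theta\mapsto e^{i\theta}$. Hence $\theta\mapsto u_{n,\theta}(1/4)$ winds once around zero and meets $r$. The inequality is (\ref{lower}). $\square$

\medskip
\emph{Proof of Theorem \ref{closed}, part 1.} Take a box at $x$. By Lemmas \ref{weak} and \ref{rays}, for each ray $r$ there is a smooth graph $w=u(z)$ through $x$ which is tangent to $\alpha$--planes of $g$ and has $u(1/4)\in r$. Different rays give different graphs. The graphs are totally geodesic, so they have different tangent planes at $x$. The quartic defined by $W_+(x)$ then has infinitely many roots, and $W_+(x)=0$. $\square$

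\medskip
We may now speak of the leaves and sheets of $g$. Let $L$ be a leaf for $g$, and let $L_n$ be leaves for $g_n$. We say that $L_n$ \emph{approximates $L$ at $y\in L$} if, in some box, pieces of $L_n$ are graphs which converge uniformly to a piece of $L$ around $y$. This does not depend on the box. Indeed, in a box at $p(y)$, take the $g_n$--sheets through points of these pieces which tend to $p(y)$. By Lemma \ref{weak}, any subsequential limit is a $g$--sheet. It has an open piece in common with the sheet through $y$, so it is that sheet.

\begin{lemma}\label{approx}
For every leaf $L$ of $g$ there are leaves $L_n$ of $g_n$, for large $n$, which approximate $L$ at all of its points.
\end{lemma}

\emph{Proof.} Fix $y_0\in L$ and a box at $p(y_0)$. Let $u_\theta$ be the $g$--sheet tangent to $w=e^{i\theta}z$ at the origin. As the box shrinks, the circle map $\theta\mapsto\arg u_\theta(1/4)$ tends to the identity in $C^1$. We may therefore assume that it is injective.

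Let $u$ be the sheet through $y_0$. Apply Lemma \ref{rays} to the ray through $u(1/4)$, and let $L_n$ be the leaf containing $u_n$. Every subsequential limit of $u_n$ is a $g$--sheet through the origin whose value at $1/4$ lies on this ray. So $u_n\to u$, and $L_n$ approximates $L$ at $y_0$.

The set of points at which $L_n$ approximates $L$ is open. Let $y$ lie in its closure, and take a box at $p(y)$. An open piece of the sheet through $y$, close to the origin, is a limit of pieces of $L_n$. Extend these pieces to sheets. Every subsequential limit is a $g$--sheet containing that open piece, so it is the sheet through $y$. Hence the set is also closed, and it is all of $L$. $\square$

\medskip
\emph{Proof of Theorem \ref{closed}, part 2.} Condition (e) of Theorem \ref{main} is open in the uniform topology. So if $g$ is Zollfrei, then so is $g_n$ for large $n$.

Conversely, suppose that the $g_n$ are Zollfrei. We verify condition (c) for $g$, by showing that $i(L,L')\le2$ for distinct leaves $L,L'$. Otherwise there are three distinct pairs $(y_j,y_j')\in L\times L'$ with $p(y_j)=p(y'_j)$. Choose approximating leaves $L_n$ and $L_n'$ by Lemma \ref{approx}.

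In a box at $p(y_j)$, the sheets $u,u'$ through $y_j,y_j'$ are transverse at the origin. So $u-u'$ has an isolated zero of degree one there. For large $n$ the approximating sheets of $L_n$ and $L_n'$ are distinct, and they meet at a point which tends to $p(y_j)$. This gives three pairs in $L_n\times L_n'$, each consisting of two different points of $F$ over one point of $M$.

The three pairs are distinct. This is clear when their limits in $M$ differ. When two of these limits agree we use the same box for both, and the pairs then lie on different pairs of sheets.

If $L_n=L_n'$, this leaf is not embedded in $M$. If $L_n\ne L_n'$, then $i(L_n,L_n')\ge3$. Both are excluded by Proposition \ref{rulings}, since the proof of Theorem \ref{main} shows that all leaves of $g_n$ are spheres. $\square$

\section{Scalar--flat K\"ahler metrics}\label{kahler}

In this section there is no nearby Zollfrei metric to supply a first $\alpha$--sphere. We find one with the Gauss--Bonnet theorem for measured foliations.

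\begin{proposition}\label{volume}
Let $(M,[g])$ be compact and ASD, and suppose that $\cF$ has a transverse volume form $\nu$. Then $e\cdot[\omega_\nu]=0$, and $[g]$ is Zollfrei if and only if $c\cdot[\omega_\nu]>0$. This inequality holds whenever $M$ is diffeomorphic to an $S^2$--bundle over $S^2$.
\end{proposition}

\emph{Proof.} By (\ref{pullback}) and (\ref{fubini}) we have $e\cdot[\omega_\nu]=0$ and
\[
c\cdot[\omega_\nu]=2\int_F e(T\cF)\wedge\nu .
\]
If this is positive, there is an $\alpha$--sphere by (A3). The closed form $\omega_\nu$ is positive on $\alpha$--planes, so condition (d) of Theorem \ref{main} holds. Conversely, if $[g]$ is Zollfrei, the proof of Proposition \ref{rulings} shows that $c$ is dual to twice an $\alpha$--sphere $S$. Then $c\cdot[\omega_\nu]=2\int_S\omega_\nu>0$. The last statement follows from (A6), as $c=c_1(\omega_\nu)$. $\square$

\begin{lemma}\label{kahlervolume}
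A scalar--flat neutral K\"ahler metric is ASD, and has a transverse volume form $\nu$ with $\omega_\nu=2\pi\omega$.
\end{lemma}

\emph{Proof.} Choose $T_\pm$ to be $J$--invariant, and orient them so that $I=J$ on $T_+$ and $I=-J$ on $T_-$. Then $\omega=g(J\cdot,\cdot)=h(I\cdot,\cdot)$ is self--dual. Locally, complete it to a basis $\omega,\sigma_1,\sigma_2$ of self--dual forms, where $\sigma_1+i\sigma_2$ has type $(2,0)$ for $J$ and $\sigma_1^2=\sigma_2^2=-\omega^2$. As $\omega$ is parallel, there is a one--form $a$ with
\[
d\sigma_1=a\wedge\sigma_2,\qquad d\sigma_2=-a\wedge\sigma_1 .
\]
Up to sign, $da$ is the Ricci form. It has type $(1,1)$, and its trace vanishes with the scalar curvature. Thus $da\wedge\sigma_1=da\wedge\sigma_2=da\wedge\omega=0$.

The $\alpha$--planes are the kernels of the simple self--dual forms
\[
\Sigma=\omega+\cos\theta\,\sigma_1+\sin\theta\,\sigma_2 .
\]
Regard $\theta$ as a fibre coordinate on $F$. The tautological form $\Sigma$ and the connection form $\vartheta=d\theta+a$ are globally defined, and $d\Sigma=\vartheta\wedge\partial_\theta\Sigma$. Put $\nu=\vartheta\wedge\Sigma$. Then
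\[
d\nu=da\wedge\Sigma-\vartheta\wedge d\Sigma=0 .
\]
The kernel of $\nu$ is the horizontal lift of the $\alpha$--plane. It is integrable because $\nu$ is closed. This recovers the known fact that $g$ is ASD, and shows that $\nu$ is a transverse volume form. Integration over $\theta$ gives $2\pi\omega$. $\square$

\medskip
\emph{Proof of Theorem \ref{sfk}.} Statements 1 and 2 are equivalent by Lemma \ref{kahlervolume} and Proposition \ref{volume}. Theorem D of \cite{LM} states that a Zollfrei scalar--flat neutral K\"ahler surface is $\CP^1\times\CP^1$, and that its metric arises from holomorphic discs. It remains to show that 3 implies 1.

A rational or ruled surface has $b_+=1$ for the complex orientation, so $b_-=1$ for the orientation of $\omega$. It is a connected sum of sphere bundles over surfaces and copies of $\CP^2$ with either orientation. It therefore has a Riemannian metric of positive scalar curvature \cite{GL}. By (A5), $b_+=1$ for the orientation of $\omega$ as well. Thus $b_2=2$ and $\tau=0$, and $(M,J)$ is a $\CP^1$--bundle over a curve of some genus $q$.

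We have $e=-c_1(M,J)$, so $e$ is non--zero on a fibre. It is orthogonal to $[\omega]$ by Proposition \ref{volume}. The intersection form has signature $(1,1)$ and $[\omega]^2>0$, so $e^2<0$. By (\ref{squares}), $e^2=-2\chi=8q-8$. Hence $q=0$, and $g$ is Zollfrei by the last statement of Proposition \ref{volume}. $\square$

\medskip
\textbf{Remark.} By Petean's classification \cite{Pet}, a simply connected compact complex surface with a neutral K\"ahler metric is rational or of general type. So a simply connected compact scalar--flat neutral K\"ahler surface is Zollfrei unless it is of general type.

\section{Examples}\label{examples}

\subsection{An explicit neighbourhood of the standard metric}
Let $h_0$ be the Riemannian product metric on $S^2\times S^2$. If an ASD metric $g$ satisfies
\[
|g(v,v)-g_0(v,v)|<h_0(v,v)\qquad\text{for all }v\ne0,
\]
then the standard rulings are definite, so $g$ is Zollfrei. This is the largest uniform ball around $g_0$ which consists of non--degenerate metrics.

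\subsection{Non--existence}
Let $M\ne S^2\times S^2$ be a compact surface bundle over $S^2$, such as $\CP^2\#\overline{\CP^2}$ or the product of $S^2$ with a surface of positive genus. It has neutral metrics with definite fibres, obtained by taking opposite signs on the fibres and on a horizontal distribution. By Theorem \ref{main}, no neutral metric with definite fibres on $M$ is ASD.

\subsection{pp--waves}
The metrics
\[
g=dY\,dT-dZ\,dX-Q(X,Y)\,dY^2
\]
of \cite{DW} are ASD for every $Q$, and descend to $T^4$ when $Q$ is periodic. With $Q_n=n^{-1}\sin(nX)$ they converge uniformly to a flat metric, while their curvature is unbounded. So the hypothesis of Theorem \ref{closed} is strictly weaker than $C^2$ convergence, even on a compact manifold. For comparison, the Lorentzian vacuum equations are not preserved by high frequency limits \cite{Bur}.

The flat torus has a parallel two--form which is positive on $\alpha$--planes. It shows that the sphere in condition (d) cannot be omitted.

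\subsection{K\"ahler metrics}
The metrics of Tod and Kamada are Zollfrei by Theorem \ref{sfk}, which recovers this part of \cite{Nak}. Flat tori have $c_1(\omega)\cdot[\omega]=0$. The difference of two hyperbolic metrics on a product of compact surfaces is scalar--flat K\"ahler with $c_1(\omega)\cdot[\omega]<0$. Thus all three signs occur.

\section{Outlook}\label{outlook}

We have shown that the Zollfrei property cannot be lost under ASD deformations, and that it is automatic for scalar--flat K\"ahler metrics on rational and ruled surfaces. We have not decided whether every compact simply connected neutral ASD manifold is Zollfrei, even when the manifold is $S^2\times S^2$. A counterexample on $S^2\times S^2$ would lie outside the uniform closure of the Zollfrei metrics. It would have no definite ruling and no transverse volume form, and two of its $\alpha$--surfaces would meet infinitely often.

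We also do not know whether the space of Zollfrei ASD conformal structures is connected modulo diffeomorphisms, or whether the closed two--form can be dropped from condition (d) of Theorem \ref{main}.

\appendix
\section{Appendix}

Here we state the results quoted in the proofs. All manifolds are closed and all foliations are smooth.

\medskip
\noindent\textbf{Foliations.}
\begin{enumerate}
\item[(A1)] (Reeb \cite{Reeb}.) A compact simply connected leaf $L$ has a neighbourhood $L\times\R^k$ which is foliated by the slices $L\times\{t\}$.
\item[(A2)] (Epstein, Millett and Tischler \cite{EMT}.) The union of the leaves with trivial holonomy is dense.
\item[(A3)] (Connes \cite[Chapter I.5]{Con}; see also \cite{Can}.) Let $\cF$ be an oriented foliation by surfaces with an invariant transverse measure. If the Euler class of $T\cF$ is positive on the associated foliation cycle, then some leaf is a sphere. For a transverse volume form $\nu$, this cycle is $\beta\mapsto\int\beta\wedge\nu$.
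\end{enumerate}

\noindent\textbf{Symplectic four--manifolds.}
\begin{enumerate}
\item[(A4)] (Liu \cite{Liu}; Ohta and Ono \cite{OO}.) If $c_1(\omega)\cdot[\omega]>0$, then $(M,\omega)$ is obtained from $\CP^2$ or from a sphere bundle over a surface by a finite number, possibly zero, of blow--ups.
\item[(A5)] (Taubes \cite{Tau}; Witten \cite{Wit}.) A symplectic four--manifold which has a Riemannian metric of positive scalar curvature has $b_+=1$.
\item[(A6)] (Li and Liu \cite{LL}; Lalonde and McDuff \cite{LaM}.) Every symplectic form on $S^2\times S^2$ is diffeomorphic to a product form. Every symplectic form on $\CP^2\#\overline{\CP^2}$ is diffeomorphic to a K\"ahler form on the blow--up of $\CP^2$ at a point. In both cases $c_1(\omega)\cdot[\omega]>0$.
\item[(A7)] (Gromov \cite{Gro}; see \cite[Sections 2.6 and 9.4]{MS}.) Distinct embedded connected closed holomorphic curves in an almost complex four--manifold meet in finitely many points, each of positive multiplicity, and a tangency has multiplicity at least two. If $I$ is tamed by a product form on $S^2\times S^2$ with factors of equal area, then the $I$--holomorphic spheres in the classes of the factors are the two rulings of a smooth product structure.
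\end{enumerate}

\end{document}
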